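\documentclass{llncs}
\usepackage{amsmath,amssymb}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\coNP}{\ensuremath{\mathsf{coNP}}}
\newcommand{\PSPACE}{\ensuremath{\mathsf{PSPACE}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\SL}{\mathrm{SL}_2(\mathbb{C})}
\newcommand{\pw}[2]{#1:\in\langle #2\rangle}
\begin{document}
\title{Finding All Solutions of Equations in Free Groups in Nondeterministic Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
Diekert, Je\.z and Plandowski described all solutions of a system of equations over a free group by a graph of exponential size, computed in \PSPACE. We show that, for systems without constraints, one can use a disjoint union of graphs of \emph{polynomial} size, which are the outputs of a nondeterministic \emph{polynomial-time} algorithm. Every path through one of these graphs yields a solution, and every solution, however long, arises in this way. The same holds in each torsion-free hyperbolic group.

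As applications, every irreducible component of a solution set over a free group is the closure of the values of a parametric word of polynomial size, and deciding whether the solution set is finite is \coNP-complete.
\end{abstract}

\section*{Introduction}

An equation over a free group is a pair of words in constants, variables and their inverses. A solution assigns group elements to the variables so that the two sides become equal. Lyndon~\cite{Lyn} described the solutions of one-variable equations by parametric words, that is, words in which some integer exponents are left open. Makanin proved that satisfiability is decidable, first in free monoids~\cite{Mak77} and then in free groups~\cite{Mak82}, and Razborov~\cite{Raz} extended the method to a description of all solutions. In the form given to it by Kharlampovich and Myasnikov~\cite{KM} and by Sela~\cite{Sela}, this description writes a solution as an alternating product of fixed homomorphisms and of automorphisms that come from surfaces, abelian groups and free factors.

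Good complexity bounds came from compression, beginning with Plandowski and Rytter~\cite{PR}, who conjectured that word equations are in \NP. Satisfiability was placed in \PSPACE{} by Plandowski~\cite{Pla} for monoids and by Guti\'errez~\cite{Gut} for groups. With rational constraints it is \PSPACE-complete~\cite{DGH}. Using the recompression technique of Je\.z~\cite{Jez}, Diekert, Je\.z and Plandowski~\cite{DJP} gave a \PSPACE{} transducer that prints a graph of exponential size describing all solutions. They deduced that finiteness of the solution set is decidable in \PSPACE. Ciobanu, Diekert and Elder~\cite{CDE} lowered the bounds to nondeterministic space $O(n\log n)$ and size $2^{O(n\log n)}$, and showed that solution sets are EDT0L languages. Ciobanu and Elder~\cite{CE} carried the description over to hyperbolic groups.

In these constructions only an exponential bound is available even for the part of the graph that a single solution uses. Descriptions built from pieces of polynomial size were known for equations in one variable~\cite{BGM} and for quadratic equations~\cite{LM}.

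We obtain such a description for all systems over free groups (Theorem~\ref{thm:main}). The pieces are graphs of a simple shape, which we call chains, and they are produced in nondeterministic polynomial time. This is the best complexity class one can expect, because printing a single chain decides satisfiability, which is \NP-hard~\cite{KLMT}. Exponentially many chains can be necessary.

Our setting is narrower than that of~\cite{DJP} in three respects. First, we allow no rational constraints; with them the theorem would imply $\NP=\PSPACE$. Second, a chain computes group elements, and the words representing them need not be reduced. Third, we do not prove the corresponding statement for free monoids, which would imply the conjecture of Plandowski and Rytter.

Several ideas are borrowed. Moving the ends of variables into the constants, compressing the constants, and treating long powers by linear Diophantine systems come from~\cite{Jez,DJP}; the last idea goes back to~\cite{KP}. We use Stallings folds~\cite{Sta} and the gates of Bestvina and Handel~\cite{BH}. Our edge count is a discrete relative of the theory of independent generators for systems of isometries~\cite{GLP,Gab} and of the distinction between thin and surface components in the Rips machine~\cite{BF}. The treatment of quadratic systems is classical~\cite{CoE,LM}. The new point is that, when all variables are shortened at the same speed, linearly many steps suffice and each step has a description of polynomial size.

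\subsubsection*{Outline}
Section~\ref{sec:pre} introduces chains and deals with quadratic systems. Section~\ref{sec:rep} states the main lemma and derives the theorem from it. The lemma is proved in Section~\ref{sec:trim}, and Section~\ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:pre}

\subsection{Equations over free groups}

For a finite alphabet $B$ let $B^\pm=B\cup B^{-1}$ and let $F(B)$ be the free group on $B$. We identify its elements with reduced words and write $|w|$ for the length. A \emph{system} over $B$ with variables $\Omega$ is a list of equations $U=V$ between words over $B^\pm\cup\Omega^\pm$. The letters of $B^\pm$ in these words are its \emph{constants}. When we count occurrences of a letter, we include those of its inverse. The \emph{size} of a system is the sum of $|B|$, $|\Omega|$, the number of equations and their total length.

A \emph{solution} is a map $\sigma:\Omega\to F(B)$ that satisfies all equations. It is \emph{graphical} if no cancellation occurs when its values are substituted into any side. The following reduction is standard~\cite{DGH,DJP}.

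\begin{proposition}\label{prop:tripod}
From a system $S$ one can compute in polynomial time a system $S'$ with additional variables such that every solution of $S'$ restricts to a solution of $S$, and every solution of $S$ extends to a graphical solution of $S'$.
\end{proposition}

Indeed, new variables bring every equation to the form $xyz=1$, where each factor is a single symbol or empty. This equation is then replaced by $x=PQ^{-1}$, $y=QR^{-1}$, $z=RP^{-1}$ with new variables $P,Q,R$.

\subsection{Chains}

We write our graphs as programs. A program over $B$ has finitely many \emph{registers}, which hold elements of $F(B)$ and are initially $1$. Let $x$ be a register and $w$ a word in registers, letters of $B$ and their inverses. There are two kinds of \emph{instructions}:
\begin{itemize}
\item the assignment $x:=w$;
\item the power instruction $\pw{x}{w}$, which chooses an arbitrary \emph{exponent} $k\in\Z$ and puts $w^k$ into $x$.
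\end{itemize}

\begin{definition}
A \emph{loop} is a sequence of instructions that may be executed any number of times, with new exponents each time. A \emph{chain} is a sequence of instructions and loops. We require that, whenever a loop is reached, executing it with all exponents zero changes no register. An \emph{output} of the chain is the tuple of final values of certain designated registers in some run. The \emph{size} of a chain is the total length of its instructions.
\end{definition}

A chain is thus a path with a cycle attached for each loop. A power instruction can be replaced by $y:=w$, $x:=1$ and a node with the two self-loops $x:=xy^{\pm1}$. This gives a graph of linear size whose edges are labelled by substitutions. There are no tests, so every path from the first node to the last has an output.

\begin{example}
Consider the loop that performs $\pw{z}{b}$, $x:=xz$, $z:=1$ for each $b\in B$ in turn. It puts an arbitrary element of $F(B)$ into $x$. If it is followed by $\pw{X}{x}$ and $\pw{Y}{x}$, the outputs are all solutions of $XY=YX$.
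\end{example}

As in the example, auxiliary registers are always reset at the end of a loop. Chains commute with homomorphisms: if each letter $b$ is replaced by a register holding $h(b)$, then the outputs are replaced by their images under $h$.

\begin{definition}
An \emph{\NP-procedure} is a nondeterministic polynomial-time algorithm that receives a system and either rejects or prints a chain all of whose outputs are solutions. It \emph{covers} a solution if this solution is an output of at least one printed chain.
\end{definition}

\subsection{Quadratic systems}

Call a system $Q$ \emph{quadratic} if every variable occurs twice or not at all. Take a polygon with boundary $UV^{-1}$ for each non-empty equation $U=V$, and glue the two edges labelled by each variable. The result is a compact surface $\Sigma$, possibly disconnected, with a finite set $P$ of vertices. Its boundary edges are the constants. Apart from variables that do not occur, a solution is a homomorphism from the fundamental groupoid $\pi(\Sigma,P)$ to $F(B)$ that sends each boundary edge to its label.

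Let $\Mod(\Sigma,P)$ be the group of isotopy classes of homeomorphisms that fix $\partial\Sigma\cup P$ pointwise and preserve the orientation of each orientable component. It acts on the solutions.

Order the boundary circles and inner vertices of each component, and choose a vertex on each boundary circle. Orient the orientable components. Orient the boundary circles too, using the induced orientation where there is one. A \emph{standard generating system} of $\pi(\Sigma,P)$ for these choices consists of the boundary edges and of arcs that cut each component into one polygon
\[
\prod_i[x_i,y_i]\prod_j z_jd_jz_j^{-1}\qquad\text{or}\qquad\prod_i x_i^2\prod_j z_jd_jz_j^{-1}.
\]
Here $z_j$ leads to the $j$-th boundary circle or inner vertex, $z_1$ is trivial, and $d_j$ runs around that circle or is empty. We use the following classical facts.

\begin{proposition}\label{prop:surf}
\begin{enumerate}
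\item[(a)] A standard generating system for given choices can be computed in polynomial time, together with assignments that convert values of the edges into values of the standard generators and back. Two standard systems for the same choices differ by an element of $\Mod(\Sigma,P)$.
\item[(b)] There are polynomially many Dehn twists $\tau_1,\dots,\tau_l$ and mapping classes $\nu_1,\dots,\nu_t$ such that every element of $\Mod(\Sigma,P)$ has the form $\tau\nu_1^{e_1}\cdots\nu_t^{e_t}$ with $\tau\in\langle\tau_1,\dots,\tau_l\rangle$ and $e_i\in\{0,1\}$. The twist curves, and the action of these classes on the standard generators, can be written down in polynomial time.
\end{enumerate}
\end{proposition}

Part (a) is the cut-and-paste proof of the classification of surfaces, in which each move is one assignment. For closed surfaces, (b) is given by the generators of Lickorish~\cite{Lic} and Chillingworth~\cite{Chi}. By the Birman exact sequence, each further point or boundary circle adds the pushes along a standard family of two-sided simple loops, each a product of two twists, at most one push along a one-sided loop, and possibly a boundary twist. Explicit lists are in \cite[Ch.~4]{FM}, \cite{Kor} and \cite[Sect.~6]{Stu}.

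The $k$-th power of the twist about a curve $c$ inserts $c^{\pm k}$ at each crossing with $c$. It is therefore computed by assignments and one power instruction. So a single loop of polynomial size applies an arbitrary element of $\langle\tau_1,\dots,\tau_l\rangle$.

\begin{lemma}\label{lem:quad}
There is an \NP-procedure that covers all graphical solutions of quadratic systems.
\end{lemma}

\begin{proof}
Let $g$ be a graphical solution of $Q$. If there is no equation, all variables get arbitrary values. Otherwise call $(Q,g)$ \emph{reducible} if an occurring variable has value $1$, or an equation has two empty sides, or both sides of an equation start with the same symbol. We can then erase the variable, delete the equation or cancel the symbol. This gives a smaller quadratic system. Its solutions yield solutions of $Q$, and one of its graphical solutions yields $g$.

Suppose that $(Q,g)$ is not reducible. The sides of the first equation start with different symbols $x,y$, which are not both constants. We may assume that $x\in\Omega^\pm$ and that $g(y)$ is a prefix of $g(x)$. Also $y\neq x^{-1}$, since no non-trivial element equals its inverse. Substitute $yx$ for $x$ and cancel the initial $y$. The new system is quadratic, has the same size, and has a graphical solution of smaller total length. On the surface, we have cut off the corner between $x$ and $y$ and glued it back along $x$. So we have another decomposition of $(\Sigma,P)$ with the same boundary edges. After finitely many such moves we reach a reducible pair $(Q',g')$, where $g'$ is the same homomorphism evaluated on the new edges.

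The procedure guesses $Q'$ and the choices for standard systems of $Q$ and $Q'$. It checks that the two standard forms agree, including the boundary labels. It then guesses a reduction of $Q'$ and calls itself on the smaller system. The chain so obtained is extended by instructions that
\begin{itemize}
\item undo the reduction and convert to the standard generators of $Q'$;
\item run the loop of twists and apply a guessed product $\nu_1^{e_1}\cdots\nu_t^{e_t}$;
\item read the result as values of the standard generators of $Q$, and convert to the edges of $Q$.
\end{itemize}
All outputs are solutions, and by Proposition~\ref{prop:surf} suitable guesses make $g$ an output. The depth of the recursion is linear. \qed
\end{proof}

\section{Representation of all solutions by chains}\label{sec:rep}

In this section we state the main lemma and assemble the chains from it.

\subsection{Transforming the system}

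Let $E$ be a system over $B$ with variables $\Omega$. Let $E'$ be a system over a new alphabet $B'$ with variables $\Omega'\subseteq\Omega$. We call $E'$ a \emph{successor} of $E$ if the two systems become identical when all symbols outside $\Omega'^\pm$ are deleted. The occurrences of variables from $\Omega'$ then cut the sides of $E$ and $E'$ into corresponding \emph{gaps}, which may be empty.

The \emph{transition system} $T(E,E')$ is a system over $B$. Its unknowns are the letters of $B'$, the variables in $\Omega\setminus\Omega'$, and a new unknown $t_X$ for each $X\in\Omega'^\pm$. Let $w$ in $E$ and $w'$ in $E'$ be corresponding gaps, preceded by the symbol $X$ and followed by the symbol $Z$. They give the equation
\begin{equation}\label{eq:gap}
w'=t_X\,w\,t_{Z^{-1}}^{-1}.
\end{equation}
At the beginning or end of a side, the corresponding factor is omitted.

Let $h$ solve $T(E,E')$ and let $\sigma'$ solve $E'$. Define $\sigma=h[\sigma']$ by
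\begin{equation}\label{eq:op}
\sigma(X)=\begin{cases}h(t_{X^{-1}})^{-1}\,h(\sigma'(X))\,h(t_X)&\text{if }X\in\Omega',\\ h(X)&\text{otherwise.}\end{cases}
\end{equation}
By~\eqref{eq:gap}, $\sigma(U)=h(\sigma'(U'))$ for corresponding sides $U$ and $U'$. Hence $\sigma$ solves $E$.

A \emph{configuration} is a pair $(E,\sigma)$ in which $\sigma$ is a graphical solution of $E$, every variable occurs and has a non-trivial value, and no side is empty.

\begin{lemma}[Main lemma]\label{lem:main}
There are a polynomial $p$ and an \NP-procedure $\mathcal P$, which receives a system and a number $m$ in unary, with the following property. For every configuration $(E_0,\sigma)$ with $E_0$ of size $n$ there are systems $E_1,\dots,E_d$ of size at most $p(n)$, with $d=O(n)$, such that
\begin{itemize}
\item $E_i$ is a successor of $E_{i-1}$;
\item $E_d$ has no variables, and each of its equations has identical sides;
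\item $\sigma=h_1[h_2[\cdots h_d[\emptyset]\cdots]]$, where $h_i$ is a solution of $T(E_{i-1},E_i)$ that $\mathcal P$ covers for $m=p(n)$.
\end{itemize}
\end{lemma}

\paragraph{Discussion.}
The maps~\eqref{eq:op} have the same form as the operators in~\cite{DJP}. There, one operator undoes one compression, and the number of operators grows with the solution. Here one operator may account for arbitrarily many compressions, and linearly many operators suffice.

\subsection{Construction of the chains}

\begin{theorem}\label{thm:main}
There is a nondeterministic polynomial-time algorithm that, given a system $S$ of equations over a free group, either rejects or prints a chain. The set of all solutions of $S$ is the union of the sets of outputs of the printed chains.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:tripod}. Guess the variables with value $1$, erase them, and delete equations with two empty sides. Any other variable that does not occur gets an arbitrary value. Let $E_0$ be the remaining system and $n$ its size.

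Guess $E_1,\dots,E_d$ within the bounds of Lemma~\ref{lem:main} and check its first two conditions. Run $\mathcal P$ on each $T(E_{i-1},E_i)$, and concatenate the chains in the order $i=1,\dots,d$, using disjoint registers. For $i>1$, the constants of the $i$-th chain are unknowns of the previous transition system; replace them by the corresponding output registers. Since chains commute with homomorphisms, the $i$-th part computes $h_1\circ\dots\circ h_i$ on the unknowns of $T(E_{i-1},E_i)$. Here each $h_j$ ranges independently over the outputs of the $j$-th chain. By~\eqref{eq:op}, one more assignment for each variable computes $h_1[\cdots h_d[\emptyset]\cdots]$.

Every output solves $E_0$ and hence gives a solution of $S$. Conversely, each solution of $S$ leads to a configuration $(E_0,\sigma)$ under suitable guesses, so it is an output by Lemma~\ref{lem:main}. \qed
\end{proof}

Listing all runs gives a \PSPACE{} transducer that prints a graph of all solutions in which every connected component has polynomial size. Since every chain has an output, the theorem also places satisfiability in \NP.

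\begin{corollary}
Theorem~\ref{thm:main} holds over every fixed torsion-free hyperbolic group $G$, with outputs read in $G$.
\end{corollary}

\begin{proof}
Let $A$ generate $G$, and bring the system to $q$ equations $x_jy_j=z_j$. We use the canonical representatives of Rips and Sela \cite[Thm.~4.2, Cor.~4.4]{RS}, in the form employed in~\cite{CE}. Every solution has a lift to $F(A)$ satisfying
\[
x_j=P_jc_{j1}Q_j,\qquad y_j=Q_j^{-1}c_{j2}R_j,\qquad z_j=P_jc_{j3}R_j.
\]
Here the words $c_{ji}$ have length $O(q)$, the relation $c_{j1}c_{j2}=c_{j3}$ holds in $G$, and the lifts of the generators have bounded length. Guess these short words, check them by Dehn's algorithm, and apply Theorem~\ref{thm:main}. Every solution of the new system projects to a solution in $G$. \qed
\end{proof}

\section{Trimming step}\label{sec:trim}

We now prove Lemma~\ref{lem:main}. The idea is to remove $r$ letters from both ends of every variable and to glue together what remains of its occurrences. As $r$ grows, the Euler characteristic of the resulting graph changes only a few times. Up to its first change, the equalities between the removed ends follow from a list of equations in which no identification of two letters is redundant. Such a list is quadratic once some unknowns have been eliminated. We start with this last point.

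\subsection{Sparse presentations}

Let $Y$ be an alphabet disjoint from $B$. Let $C_1,\dots,C_l$ be non-empty words over $Y^\pm$ such that no letter of $Y$ occurs twice in $C_1\cdots C_l$. A \emph{power word} is a word in the symbols $y^{\pm1}$ and $C_j^k$ with $|k|\ge2$. Its size is the number of symbols, regardless of the exponents.

\begin{definition}
Let $h$ be a solution of a system $T$ over $B$. A \emph{sparse presentation} of $h$ consists of $Y$ and $C_1,\dots,C_l$ as above, a map $g:Y\to F(B)\setminus\{1\}$, a set $Y_0\subseteq Y$ of letters with $|g(y)|=1$, a list $R$ of equations between power words, and a power word $\theta(x)$ for each unknown $x$ occurring in $T$. We require:
\begin{enumerate}
\item[(S1)] $h(x)=g(\theta(x))$ for these unknowns, and $g$ is a graphical solution of $R$.
\item[(S2)] For every sublist $R'$ of $R$,
\[
\sum_{(u=v)\in R'}|g(u)|\ \le\sum_{y\text{ occurs in }R'}|g(y)|.
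\]
\item[(S3)] For each equation $U=V$ of $T$, an identity $\theta(UV^{-1})=\prod_i w_is_i^{\pm1}w_i^{-1}$ in $F(Y\cup B)$ is given. Each $s_i$ is $uv^{-1}$ with $(u=v)\in R$, or $yg(y)^{-1}$ with $y\in Y_0$. The $w_i$ are products of power words and constants.
\end{enumerate}
The \emph{size} of the presentation is $|Y|$ plus the total size of these words and identities. The lengths of the values of $g$ do not count.
\end{definition}

If the occurring unknowns have values of polynomial length, then $h$ has a sparse presentation of polynomial size: let $Y=Y_0$ be a copy of $B$ and let $R$ be empty.

\begin{lemma}\label{lem:sparse}
There is an \NP-procedure $\mathcal P$ that, given $T$ and $m$ in unary, covers every solution of $T$ with a sparse presentation of size at most $m$.
\end{lemma}

\begin{proof}
Fix such a presentation.

\emph{Elimination.} Count occurrences with the powers written out. As long as some $y\in Y\setminus Y_0$ occurs exactly once in the remaining equations of $R$, remove the equation containing it and call $y$ its \emph{pivot}. Let $R'$ be what is left, and let $n_y$ count the occurrences of $y$ in $R'$. By (S1) and (S2),
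\[
\sum_{n_y>0}(n_y-2)\,|g(y)|\le0.
\]
A negative term comes from a letter of $Y_0$ and equals $-1$. Since $n_y\le3(n_y-2)$ for $n_y\ge3$, we get
\[
\sum_{n_y\ge3}n_y\,|g(y)|\le3|Y_0|\le3m.
\]
Call $y$ \emph{fixed} if $y\in Y_0$ or $n_y\ge3$. Write out the powers in $R'$ and substitute the values of the fixed letters. The result is a quadratic system $Q$ of length at most $5m$, and $g$ solves it graphically. From now on the equations of $R'$ are written without powers, also in (S3).

\emph{Exponents.} Replace every remaining exponent in $R$, in the $\theta(x)$ and in the $w_i$ by its own integer parameter. Exchanging one letter of each $C_j$ for $C_j$ gives a new basis of $F(Y\cup B)$. In this basis each identity in (S3) says that a product of polynomially many syllables $z^\ell$ is trivial. Here $\ell$ is an affine form, and the parameters belonging to $C_j$ appear only when $z=C_j$.

For the true exponents this product reduces to the empty word by two operations: merging adjacent syllables with the same base, and deleting a syllable with exponent zero. Record the equation $\ell=0$ for each deleted syllable. This gives, for each $j$, a linear system $D_j$ of polynomial size in the parameters of $C_j$. The true exponents satisfy these systems, and the identities hold for all their integer solutions.

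One solution $k^0$ of $D_j$ and a basis $k^1,\dots,k^t$ of its homogeneous solutions can be found in polynomial time~\cite{KB}. Suppose that a register $c$ holds the value of $C_j$. Execute $\pw{z_i}{c}$ for $1\le i\le t$, and compute $c^{k^0_e}\prod_i z_i^{k^i_e}$ for each parameter $e$ by repeated squaring. This produces the powers of $C_j$ for an arbitrary solution of $D_j$.

\emph{The chain.} First assign the fixed letters their values, and run a chain for $Q$ from Lemma~\ref{lem:quad}. Give arbitrary values to all other letters of $Y$ that are not pivots. Then solve the removed equations for their pivots, in the reverse order of removal. Produce the powers of $C_j$ as soon as all letters of $C_j$ have values. Finally output $\theta(x)$ for each occurring unknown, and arbitrary values for the other unknowns.

This order of evaluation is possible. A removed equation contains no pivot of an equation removed earlier. If it contains a power of $C_j$, then every letter of $C_j$ occurs in it at least twice, so none of these letters is its own pivot either.

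The procedure guesses the presentation without the exponents and with the values of the fixed letters only. It also guesses the pivots and the reductions of the identities, and checks the syntactic conditions used above. In every run of the chain, the letters of $Y_0$ have their prescribed values and $R$ holds for some solution of the systems $D_j$. By (S3) the output solves $T$. With the correct guesses, $h$ is an output. \qed
\end{proof}

\subsection{Trimmings and their potential}

Fix a configuration $(E,\sigma)$ over $B$ with $s$ equations. Let $N$ bound both $s$ and the number of occurrences of variables. All graphs below are labelled by $B^\pm$, and each edge $e$ has an inverse $e^{-1}$ with the inverse label. We write $\|\Gamma\|$ for the number of unoriented edges and $\chi(\Gamma)$ for the Euler characteristic.

The \emph{text} $W$ is a disjoint union of $s$ paths, one for each equation $U=V$, spelling the reduced word $\sigma(U)=\sigma(V)$. Each symbol $X\in\Omega^\pm$ on either side determines an oriented subpath, called a \emph{copy} of $X$. The reverse of a copy of $X$ counts as a copy of $X^{-1}$.

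A \emph{trimming} is a map $\lambda:\Omega^\pm\to\mathbb N$. A variable $X$ is \emph{alive} if $\lambda(X)+\lambda(X^{-1})<|\sigma(X)|$, and \emph{dead} otherwise. The \emph{core} of a copy of a live $X$ is obtained by deleting its first $\lambda(X^{-1})$ and its last $\lambda(X)$ edges. Let $\Gamma_\lambda$ be the quotient of $W$ in which, for each live variable, the cores of all its copies are identified. Put
\[
\Phi(\lambda)=\chi(\Gamma_\lambda)+\text{the number of occurrences of live variables}.
\]
An integer $r$ also denotes the constant trimming with value $r$.

\begin{lemma}\label{lem:pot}
We have $s\le\Phi(\lambda)\le2N$. If $\lambda\le\mu$, then $\Phi(\mu)\le\Phi(\lambda)$. In case of equality the same variables are alive, and $\Gamma_\mu\to\Gamma_\lambda$ is a homotopy equivalence.
\end{lemma}

\begin{proof}
We pass from $\Gamma_\mu$ to $\Gamma_\lambda$. If a variable with $k$ occurrences is alive for $\lambda$ only, identify the first vertices of its $k$ cores. This lowers $\chi$ by at most $k-1$, while the second term of $\Phi$ grows by $k$.

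Then extend the identifications along the cores, one edge at a time. Each non-trivial step folds two edges with the same origin and label. A fold is a homotopy equivalence if the two edges have different endpoints, and otherwise it raises $\chi$ by one. This proves the last two assertions.

Finally, $\chi(\Gamma_\lambda)$ is at most the number of components, which is at most $s$, and $\Phi=s$ when all variables are dead. \qed
\end{proof}

In particular $\chi(\Gamma_\lambda)\ge s-N$.

\subsubsection*{The successor given by a trimming}
Call a vertex of $\Gamma_\mu$ \emph{marked} if it is the image of an end of a core or of an end of $W$. There are at most $4N$ marked vertices. Every other vertex has degree two, because each identification between its preimages includes both adjacent edges. Every component contains a marked vertex. So the marked vertices cut $\Gamma_\mu$ into at most $4N-\chi(\Gamma_\mu)\le5N$ \emph{arcs}. Orient the arcs and take them as the new alphabet $B'$.

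Each side of $E$ divides its path in $W$ into cores and the pieces around them. Replace each core by its variable and each other piece by the word of arcs that it traverses. This gives a successor $E_\mu$ of $E$. Let $\sigma_\mu(X)$ be the word of arcs traversed by the core of $X$. The text has reduced labels, so its image does not backtrack, and $(E_\mu,\sigma_\mu)$ is a configuration.

Let $h_\mu$ send each arc to its label, each $t_X$ to the last $\mu(X)$ letters of $\sigma(X)$, and each dead variable to its value. Then $h_\mu$ solves $T(E,E_\mu)$, and $\sigma=h_\mu[\sigma_\mu]$.

Call a configuration \emph{tight} if distinct edges of its graph $\Gamma_0$ have distinct labels. Cores begin and end at marked vertices, so they identify whole traversals of arcs. Hence the graph $\Gamma_0$ of $(E_\mu,\sigma_\mu)$ is $\Gamma_\mu$ with each arc turned into one edge. Therefore
\begin{equation}\label{eq:tight}
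(E_\mu,\sigma_\mu)\text{ is tight, and its potential at }0\text{ equals }\Phi(\mu).
\end{equation}

\subsection{Lowering the potential}

\begin{lemma}\label{lem:step}
Let $(E,\sigma)$ be a tight configuration with at least one variable and with $\rho$ occurrences of constants. There is a trimming $\mu$ such that $\Phi(\mu)<\Phi(0)$, the system $E_\mu$ has at most $\rho+104N^2$ occurrences of constants, and $h_\mu$ has a sparse presentation of size polynomial in $\rho+N+|B|$.
\end{lemma}

The proof occupies this subsection. Let $r$ be the largest integer with $\Phi(r)=\Phi(0)$. By Lemma~\ref{lem:pot}, all variables are alive for $r$, and $\Gamma_j\to\Gamma_0$ is a homotopy equivalence for $j\le r$. By tightness, a path without backtracking in $\Gamma_0$ has a reduced label. Thus
\begin{equation}\label{eq:inj}
\text{for }j\le r\text{ and every vertex }v\text{, the labelling embeds }\pi_1(\Gamma_j,v)\text{ into }F(B).
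\end{equation}

If $r\le1$, take $\mu=r+1$. Each copy then has at most four edges outside its core. So $E_\mu$ has at most $\rho+4N$ constants, and all unknowns occurring in $T(E,E_\mu)$ have values of length at most $\rho+4N$. This settles the case $r\le1$, and we assume $r\ge2$ from now on.

\subsubsection*{Legal paths}
Let $1\le j\le r$, and let two distinct vertices of $W$ have the same image in $\Gamma_j$. Then both have $j$ edges on either side. Suitably oriented, the paths of length $2j$ centred at them have the same label, and the paths of length $2$ centred at them have the same image in $\Gamma_{j-1}$. This holds for corresponding vertices of two cores, and so in general by transitivity.

A \emph{gate} is a maximal non-empty set of edges with the same origin and label. By the previous paragraph, the $2s$ ends of $W$ give $2s$ vertices of degree one in $\Gamma_j$. Every other vertex has exactly two gates, and all edges of a gate have the same image in $\Gamma_{j-1}$. A path is \emph{legal} if its label is reduced.

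For a gate $\gamma$ of $\Gamma_r$, lift one of its edges to $W$ and read $r$ letters starting with this edge, stopping early if $W$ ends. The resulting word $w(\gamma)$ does not depend on the choices. It has length $r$ whenever $\gamma$ has more than one edge.

A vertex is \emph{periodic} if it has two gates, and their words are the prefixes of length $r$ of $c^\omega$ and $(c^{-1})^\omega$ for some word $c$ with $1\le|c|\le r/2$. Equivalently, the word of length $2r$ centred at the vertex has a period of at most $r/2$. Let $\Pi$ be the subgraph of $\Gamma_r$ induced by the periodic vertices.

\begin{lemma}\label{lem:legal}
The following hold in $\Gamma_r$.
\begin{enumerate}
\item[(a)] Let $|w(\gamma)|=r$. Every shorter legal path starting in $\gamma$ extends to a legal path of length $r$, and all such paths of length $r$ have label $w(\gamma)$.
\item[(b)] A legal path of length at most $r$ visits each non-periodic vertex at most six times.
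\item[(c)] Each component of $\Pi$ contains at most one simple cycle.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a legal path with label $u$ that starts in $\gamma$. Let $\gamma'$ be the gate through which it can be legally continued, and put $w(\gamma')=1$ if there is none. Then
\begin{equation}\label{eq:ahead}
w(\gamma)\text{ is the word }u\,w(\gamma')\text{ truncated to at most }r\text{ letters}.
\end{equation}
For one edge this follows by lifting the edge to $W$, and in general it follows by induction. This proves (a).

Suppose that a legal path visits a vertex twice in the same direction, at distance at most $r/2$. Let $c$ be the label between the two visits. Applying~\eqref{eq:ahead} to this subpath and to its reverse shows that the vertex is periodic. There are two directions, and a vertex of degree one can only be an end of the path. This proves (b).

At a periodic vertex $v$, take $c=c_v$ as short as possible. The group $\langle c_v\rangle$ does not depend on the order of the two gates. Let an edge with label $b$ lead from $v$ to a periodic vertex $v'$. The words centred at $v$ and $v'$ overlap in $2r-1\ge|c_v|+|c_{v'}|$ letters. By the theorem of Fine and Wilf their least periods agree, so $\langle c_{v'}\rangle=b^{-1}\langle c_v\rangle b$. Hence the label of a closed path in $\Pi$ at $v$ normalizes $\langle c_v\rangle$. In a free group this normalizer is cyclic. By~\eqref{eq:inj}, $\pi_1(\Pi,v)$ is cyclic, which proves (c). \qed
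\end{proof}

Choose any $M$ vertices of $\Gamma_r$, including the marked ones, and call them \emph{nodes}. They cut $\Gamma_r$ into a set $Y$ of at most $M+N$ \emph{segments}, each of which is a legal path. The simple cycles of $\Pi$ are disjoint. So they are words $C_1,\dots,C_l$ over $Y^\pm$ in which no letter occurs twice.

\begin{lemma}\label{lem:power}
A legal path between nodes that visits each non-periodic vertex at most $k\ge1$ times is a power word of size $O(k(M+N)^2)$.
\end{lemma}

\begin{proof}
A segment not contained in $\Pi$ has a non-periodic vertex, so it is traversed at most $2k$ times. Between such traversals the path runs without backtracking in one component of $\Pi$. By Lemma~\ref{lem:legal}(c), this part has the form $u$ or $uC_j^eu'$, where $u$ and $u'$ have at most $2|Y|$ letters. Powers with $|e|\le1$ are written out. \qed
\end{proof}

\subsubsection*{Choice of the trimming}
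A vertex of a copy of $X$ is \emph{inner} if its distance from both ends exceeds $r$. Its image in $\Gamma_r$ is the same for all copies. If at least two inner vertices have non-periodic images, let the $\mu$-core of $X$ run from the first of them to the last. Otherwise put $\mu(X)=\mu(X^{-1})=|\sigma(X)|$, so that $X$ is dead. Then $\mu\ge r+1$, and hence $\Phi(\mu)<\Phi(0)$.

A \emph{remnant} is one of the two parts of a copy outside its $\mu$-core, or a whole copy of a dead variable. Up to orientation there are at most $2N$ remnants. A remnant consists of at most two end paths of length $r$ and a part with at most one further non-periodic vertex. By Lemma~\ref{lem:legal}(b), its image in $\Gamma_r$ visits each non-periodic vertex at most $13$ times.

The at most $4N$ marked vertices of $\Gamma_\mu$ have non-periodic images in $\Gamma_r$. Each constant of $E_\mu$ corresponds to a subpath of $W$ that ends over a marked vertex. The last edge of this subpath is a constant of $E$ or lies in a remnant of the same side. So $E_\mu$ has at most $\rho+2N\cdot4N\cdot13=\rho+104N^2$ constants.

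It remains to construct the sparse presentation. All paths are now taken in $\Gamma_r$.

\subsubsection*{The equations}
The \emph{tail} of a copy of $X\in\Omega^\pm$ is the image of its last $r$ edges. There are at most $2N$ tails. All tails of $X$ start in one gate $\gamma_X$, and $|w(\gamma_X)|=r$.

Choose a \emph{default} edge in each gate, and write $e^*$ for the default edge in the gate of $e$. Whenever $C_jC_j$ is legal, we take all edges of $C_j$ and $C_j^{-1}$ as defaults. This is consistent, since the cycles are disjoint and such a cycle uses both gates at each of its vertices.

A tail contains only $O(N^2)$ non-default edges. To see this, apply Lemmas~\ref{lem:legal}(b) and~\ref{lem:power}, with the marked vertices and the ends of tails as nodes. The powers consist of default edges. A non-default edge starts at a vertex of degree at least three, so it is the first edge of one of the other letters.

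Let $D(e,\ell)$ be the legal path of length $\ell$ that starts with $e$ and continues along default edges. In all uses below it exists by Lemma~\ref{lem:legal}(a). Let $\hat p_X$ be the path $D(e,r)$ for the default edge $e$ of $\gamma_X$. For a tail $p=e_1\cdots e_r$ of $X$, put
\[
p_0=\hat p_X,\qquad p_i=e_1\cdots e_{i-1}\,D(e_i,r-i+1)\quad(1\le i\le r).
\]
Then $p_r=p$, and $p_{i-1}$ arises from $p_i$ by the replacement
\begin{equation}\label{eq:repl}
D(e_i,\ell)\ \longrightarrow\ D(e_i^*,\ell),\qquad \ell=r-i+1.
\end{equation}
It changes nothing when $e_i$ is a default edge. So $O(N^2)$ replacements turn any tail of $X$ into $\hat p_X$.

Let $\Lambda$ consist of $0$, $r$ and the lengths $\ell$ of the non-trivial replacements, taken over all tails. Thus $|\Lambda|=O(N^3)$. For each non-default edge $e$ of $\Gamma_r$, cut both $D(e,r)$ and $D(e^*,r)$ at the distances in $\Lambda$ from their origin. Let $R$ be the list of equations between corresponding pieces.

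Write $\chi=\chi(\Gamma_r)$. The graph $\Gamma_r$ has $2(\|\Gamma_r\|+\chi)-2s$ gates and $2\|\Gamma_r\|$ oriented edges. So the number of non-default edges is
\[
z=2s-2\chi\le2N,
\]
and $R$ has $O(N^4)$ equations.

\subsubsection*{Counting edges}
Form a multigraph $L$ whose vertices are the unoriented edges of $\Gamma_r$. For each non-default $e$ and each $1\le i\le r$, join the $i$-th edge of $D(e,r)$ to the $i$-th edge of $D(e^*,r)$ by a \emph{link}. There are $zr$ links.

\begin{lemma}\label{lem:forest}
The multigraph $L$ is a forest.
\end{lemma}

\begin{proof}
The map $\Gamma_r\to\Gamma_0$ is obtained by identifying, for each $X$, corresponding edges of all tails of $X$. By~\eqref{eq:repl}, each edge of such a tail is connected in $L$ to the corresponding edge of $\hat p_X$. So edges with the same image in $\Gamma_0$ lie in one component, and $L$ has at most $\|\Gamma_0\|$ components. The cycle rank of $L$ is therefore at most $zr-\|\Gamma_r\|+\|\Gamma_0\|$. It suffices to prove
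\[
\|\Gamma_{j-1}\|\le\|\Gamma_j\|-z\qquad(1\le j\le r).
\]

Let $G_j$ be the graph whose vertices are the gates of $\Gamma_j$, and in which each unoriented edge $e$ of $\Gamma_j$ joins the gate of $e$ to the gate of $e^{-1}$. A cycle in $G_j$ gives a closed path without backtracking in $\Gamma_j$ whose label is $(bb^{-1})^k$. This contradicts~\eqref{eq:inj}, so $G_j$ is a forest. Since $\chi(\Gamma_j)=\chi$, the number of its components is
\[
2(\|\Gamma_j\|+\chi)-2s-\|\Gamma_j\|=\|\Gamma_j\|-z.
\]
All edges in one component have the same unoriented image in $\Gamma_{j-1}$, and the inequality follows. \qed
\end{proof}

\subsubsection*{The presentation}
Take as nodes the marked vertices of $\Gamma_r$, the images of the marked vertices of $\Gamma_\mu$, and the ends of the following paths: the tails, the $\hat p_X$, the pieces in $R$, and the edges coming from constants of $E$. There are polynomially many nodes. Let $Y$ be the set of segments and $g(y)$ the label of $y$. Let $Y_0$ be the set of edges coming from constants.

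For $X$ alive under $\mu$, let $m_X$ be the image of the part of the $r$-core that follows the $\mu$-core. For dead $X$, let $m_X$ be the image of the whole $r$-core. Define
\[
\theta(t_X)=m_X\,\hat p_X\quad(X\text{ alive}),\qquad
\theta(X)=\hat p_{X^{-1}}^{\,-1}\,m_X\,\hat p_X\quad(X\text{ dead}).
\]
For an arc $b'\in B'$ occurring in $E_\mu$, let $\theta(b')$ be its image in $\Gamma_r$.

Each path used here is legal. It either has length at most $r$ or lies in a concatenation of remnants and edges of constants. So it visits each non-periodic vertex $O(\rho+N)$ times, and by Lemma~\ref{lem:power} it is a power word of polynomial size.

Condition (S1) follows from Lemma~\ref{lem:legal}(a).

For (S2), consider a sublist $R'$. The left side of the inequality counts the links belonging to $R'$. They form a forest by Lemma~\ref{lem:forest}. Their endpoints are edges of segments occurring in $R'$, and the right side counts all edges of these segments.

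For (S3), consider an equation~\eqref{eq:gap} of $T(E,E_\mu)$. Applying $\theta$ to its left side gives the image of the corresponding piece of $W$. Applying $\theta$ to its right side gives the same word, except that each tail of each $X$ is replaced by $\hat p_X$, and each edge $y$ of a constant is replaced by $g(y)$. A tail needs $O(N^2)$ replacements~\eqref{eq:repl}, and each of them consists of fewer than $|\Lambda|$ applications of equations in $R$. Every application contributes one conjugate of a relator. Its conjugator is a prefix of the current word, and so has polynomial size. This gives the required identity and completes the proof of Lemma~\ref{lem:step}. \qed

\subsection{Proof of Lemma~\ref{lem:main}}

Let $\mathcal P$ be the procedure of Lemma~\ref{lem:sparse}. The bound $N=n$ is valid for $E_0$ and for all its iterated successors. First apply the trimming $0$. It does not increase the number of constants, and the unknowns occurring in its transition system have values of length at most $n$. So $h_1$ has a sparse presentation of polynomial size. By~\eqref{eq:tight} the new configuration is tight.

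Now apply Lemma~\ref{lem:step} as long as a variable is left. By~\eqref{eq:tight} and Lemma~\ref{lem:pot}, this happens at most $2n$ times. Every system on the way has at most $5n$ letters in its alphabet and $O(n^3)$ occurrences of constants. So one polynomial in $n$ bounds the sizes of all systems and all sparse presentations. The last system has no variables and has a graphical solution, so its equations have identical sides. \qed

\section{Applications}\label{sec:app}

Call a chain without loops a \emph{parametric word}. It is a compressed form of a tuple of parametric words in Lyndon's sense, with nested exponents allowed. The \emph{Zariski topology} on $F(B)^\Omega$ is the coarsest topology in which all solution sets are closed.

\begin{theorem}\label{thm:param}
Every chain can be turned in polynomial time into a parametric word whose outputs form an irreducible, dense subset of the outputs of the chain. Hence every irreducible component of a solution set over a free group is the closure of the outputs of a parametric word of polynomial size.
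\end{theorem}

\begin{proof}
Embed $F(B)$ in $\SL$ as a Schottky group. Then every non-trivial element has eigenvalues $\xi^{\pm1}$ with $|\xi|>1$. We work in the variety $\SL^M$, where $M$ is the number of registers. Its topology induces a finer topology than the one above, so it suffices to prove irreducibility and density there.

Consider a parametric word with exponents $k_1,\dots,k_m$, and a polynomial $f$ in the entries of its final register values. Fix all exponents except $k_i$. Then $f$ is constant or a Laurent polynomial in $\xi^{k_i}$, for a suitable $\xi$ with $|\xi|>1$. So it vanishes for all $k_i$ or for only finitely many.

Suppose that $ff'$ vanishes on $\Z^m$. By induction on $m$, for each value of $k_m$ one of the two factors vanishes for all $k_1,\dots,k_{m-1}$. One factor does so for infinitely many $k_m$, and then it vanishes everywhere. Thus the register contents produced by a parametric word form an irreducible set.

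Now take the first loop of a chain, and let $V_i$ be the closure of the register contents after $i$ rounds. These sets are irreducible. Choosing zero exponents shows $V_i\subseteq V_{i+1}$. By dimension, $V_i=V_{i+1}$ for some $i\le3M$. A round with fixed exponents is a morphism of varieties, so every round maps this $V_i$ into itself. Hence we can replace the loop by $3M$ copies of its body without changing the closure, at this point or later. Treat all loops in this way, from left to right.

By Theorem~\ref{thm:main}, a solution set is a finite union of the irreducible closures so obtained. Its irreducible components are among them. \qed
\end{proof}

In particular, a chain has either one output or infinitely many. This shows that exponentially many chains can be needed. Let $a,b$ be distinct generators and put $y=Xa^{-1}$. The system
\[
[X,y]=[X,aya^{-1}]=[X,byb^{-1}]=1
\]
has exactly the solutions $1$ and $a$, because maximal cyclic subgroups of a free group are malnormal. So $k$ independent copies of it need $2^k$ chains.

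The last result improves the \PSPACE{} bound for finiteness in~\cite{DJP}.

\begin{theorem}
Deciding whether a system of equations over a free group has finitely many solutions is \coNP-complete.
\end{theorem}

\begin{proof}
After adding a variable that does not occur, a system over a non-trivial free group has infinitely many solutions exactly when it is satisfiable. So hardness follows from~\cite{KLMT}.

By Theorems~\ref{thm:main} and~\ref{thm:param}, there are infinitely many solutions exactly when one of the resulting parametric words has two different outputs. We show that exponents with polynomially many bits then suffice to exhibit two such outputs. These exponents can be guessed, and the outputs can be compared in polynomial time, because the compressed word problem of a free group is in $\mathsf P$~\cite{Loh}.

Let the exponent vector $k^*$ give an output different from the one for zero exponents. Add assignments that compute the quotient $u$ of the two outputs in a coordinate where they differ. If the base of a power instruction is trivial in the run $k^*$, fix its exponent to be $0$. Let $c_1,\dots,c_m$ be the bases of the other power instructions.

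Evaluate the program on $2\times2$ matrices. Use adjugates for inverses, and use $\alpha_iI+\beta_ic_i$ for the $i$-th power, with indeterminates $\alpha_i,\beta_i$. By the Cayley--Hamilton theorem, every run is a specialization of this evaluation. In the run $k^*$ the matrices $c_1,\dots,c_m,u$ are not scalar. For each of them, choose an off-diagonal entry or the difference of the diagonal entries that is non-zero in this run. The product of these choices is a non-zero polynomial $f$, whose degree $\Delta$ has polynomially many bits.

Multiply $(\alpha_i,\beta_i)$ by $t\ne0$. We can keep all later powers unchanged by multiplying the later $\beta_j$ by suitable powers of $t$. Then every matrix, and hence $f$, is multiplied by a power of $t$.

Suppose that $k_1,\dots,k_{i-1}\in\{0,\dots,\Delta\}$ have been chosen so that $f$ is still a non-zero polynomial in the remaining indeterminates. Then $c_i$ is a non-trivial element of $F(B)$. Its powers $c_i^0,\dots,c_i^\Delta$ therefore give pairwise non-proportional pairs $(\alpha_i,\beta_i)$. By the previous paragraph, the pairs that make $f$ vanish identically in the later indeterminates form a cone. This cone lies in the zero set of a non-zero polynomial of degree at most $\Delta$, so it contains at most $\Delta$ lines. Hence some $k_i\in\{0,\dots,\Delta\}$ keeps $f$ non-zero. After the last choice we have $u\ne1$, as required. \qed
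\end{proof}

\end{document}
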